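\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\fz}{\mathbb{F}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\fx}{\mathcal{F}}
\newcommand{\kx}{\mathcal{K}}
\newcommand{\ps}{\mathscr{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\crs}{\operatorname{cr}}

\begin{document}
\title{Which mixed $q$-Gaussian algebras are free group factors?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

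\begin{abstract}
We decide, up to a logarithmic factor, which mixed $q$-Gaussian algebras are free group factors. Let $Q=(q_{ij})$ be a finite or infinite structure array with $\sup|q_{ij}|<1$, and call $|I|^{-1}\sum_{i,j\in I}q_{ij}^2$ the density of a finite set $I$ of generators. If all densities are below a universal constant, then the $C^*$-algebra and the von Neumann algebra of $Q$ are isomorphic to those of a free semicircular system. No decay of the entries is needed. If a single set $I$ has density above a fixed power of $\log|I|$, then the von Neumann algebra is not a free group factor, nor even a free factor of one.
\end{abstract}

\section{Introduction}

Bo\.zejko and Speicher \cite{BS94} deformed Voiculescu's semicircular systems by means of the relations
\begin{equation}\label{qcomm}
l_i^*l_j-q_{ij}l_jl_i^*=\de_{i=j},\qquad q_{ij}=q_{ji}\in(-1,1).
\end{equation}
In the Fock representation, the operators $X_i=l_i+l_i^*$ generate a $C^*$-algebra $A_Q$ and a tracial von Neumann algebra $\Ga_Q$, the mixed $q$-Gaussian algebras with \emph{structure array} $Q=(q_{ij})$. The index set is finite or countable, and we always assume $q_\infty:=\sup|q_{ij}|<1$. For $Q=0$ one obtains a free group factor. The following is the mixed $q$-Gaussian case of a question recorded by Nelson and Zeng \cite[Question 1.1]{NZ18}.

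\begin{question}\label{ques}
For which arrays $Q$ is $\Ga_Q$ a free group factor?
\end{question}

The known positive answers come from the free transport of Guionnet and Shlyakhtenko \cite{GS14}. For $N$ generators they require all entries to be smaller than a constant depending on $N$ \cite{Dab,GS14,NZ16}. For infinitely many generators, Nelson and Zeng \cite{NZ18} require essentially that $\sum_i(\sum_j|q_{ij}|^{1/2})^2$ be small. The known negative answers concern constant arrays in infinitely many variables: these are not free when $q\ne0$ \cite{BCKW,Cas}, and Ding and Yang \cite{DY} showed that they remember $q$. The problem for finitely many generators and larger $q$ is listed as open in \cite{DY}. The recent isomorphism of all free group factors \cite{OAI}, which we do not use, shows that the number of generators alone cannot be an obstruction.

In this paper we show that one quantity governs both directions. For a finite nonempty set $I$ of indices put
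\[
\rho(I)=\frac1{|I|}\sum_{i,j\in I}q_{ij}^2,\qquad\text{and let}\qquad \rho(Q)=\sup_I\rho(I).
\]

\begin{theorem}\label{thmiso}
There is a universal constant $c>0$ with the following property. If $\rho(Q)\le c$, then $A_Q$ is generated by a free semicircular system with the same index set. In particular $\Ga_Q\cong L(\fz_N)$, where $N\le\infty$ is the number of generators.
\end{theorem}

\begin{theorem}\label{thmnon}
There are a universal constant $\kappa$ and a constant $C$ depending only on $q_\infty$ with the following property. Suppose that some finite set $I$ with $|I|\ge2$ satisfies
\[
\rho(I)\ge C(\log|I|)^\kappa .
\]
Then $\Ga_Q$ is not an interpolated free group factor, and neither is $\Ga_Q*B$ for any tracial von Neumann algebra $B$. Moreover, $A_Q$ is not isomorphic to the $C^*$-algebra of a free semicircular system.
\end{theorem}

The two theorems locate the transition in several natural families.

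\begin{cor}\label{cormain}
\begin{enumerate}
\item[(i)] Let $q_{ij}=q(i+j)^{-\alpha}$ for $i,j\in\nz$, where $\alpha\ge0$ and $0<|q|<1$. If $\alpha\ge\frac12$ and $2q^2\le c$, then $\Ga_Q\cong L(\fz_\infty)$. If $\alpha<\frac12$, then $\Ga_Q$ is not a free group factor, however small $q$ is.
\item[(ii)] All arrays of sufficiently small $\ell^p(\nz\times\nz)$-norm give $L(\fz_\infty)$ if and only if $p\le4$.
\item[(iii)] Let $Q$ be $q$ times the adjacency matrix of a countable graph. If the graph is a union of $k$ forests and $2kq^2\le c$, then $\Ga_Q$ is a free group factor. If the graph has a subgraph on $n\ge2$ vertices of average degree at least $Cq^{-2}(\log n)^\kappa$, then it is not.
\end{enumerate}
\end{cor}

Part (ii) contains the isomorphism theorem of \cite{NZ18}, apart from its numerical constant. In (i), the hypothesis of \cite{NZ18} needs $\alpha>3$, while at $\alpha=\frac12$ the rows of $Q$ are not even square summable. The first half of (iii) covers lattices, trees of infinite degree and all planar graphs. The second half covers complete graphs, but also finite graphs of arbitrarily large girth. Thus $\Ga_Q$ can fail to be a free group factor although any $g$ of its generators generate one, with $g$ as large as we like. For constant arrays, the theorems say that $\Ga_q(\rz^N)$ is a free group factor when $q^2N\le c$, and is not when $q^2N\ge C(\log N)^\kappa$.

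Our answer to Question \ref{ques} is not complete. We do not know whether the logarithm in Theorem \ref{thmnon} can be removed, and we have not optimized $c$ or $\kappa$.

Let us describe the proofs and their relation to earlier work. For Theorem \ref{thmiso} we adjoin one generator at a time and transport it along a flow. Flows were used for free transport in \cite{DGS}, and triangular transport in \cite{Jek}. The $\ell^1$-norms on power series used in \cite{GS14,NZ18} cannot detect an $\ell^2$ condition. We replace them by a norm on curve diagrams, in which a parity argument gives every closed loop a weight at most $\sum_jq_{nj}^2$.

For Theorem \ref{thmnon} we observe that on a dense set of generators $X_i$ is close to a multiple of $\sum_jq_{ij}X_jX_iX_j$. Such averages appear in \cite{BKS,BCKW,Cas,DY}, where they are taken over infinitely many variables and give exact identities. Here the relation has an error, which may be much larger than the entries of $Q$. We correct $X$ to a nearby tuple $Z$ that satisfies a relation of this kind with a far smaller error. We then show that the relation keeps $Z$ close to its unitary orbit under the free malleable deformation, which is impossible in a free group factor. This last step uses Popa's doubling argument \cite{Pop}, with the spectral gap of the linearized relation in place of a nonamenable commutant.

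Section 2 collects background. We construct the transport and prove Theorem \ref{thmiso} in Section 3. The tuple $Z$ is constructed in Section 4. Section 5 proves Theorem \ref{thmnon} and Corollary \ref{cormain}.

\section{Preliminaries}

\subsection{Mixed $q$-Gaussian algebras}

We refer to \cite{BS94,Kro,JZ} for the facts in this subsection and the next. For a word $w$ in the indices, let $e_w$ be the corresponding simple tensor. Write $\|\xi\|_0$ for the $\ell^2$-norm of the coefficients of a tensor $\xi$. In degree $k$, the inner product of the Fock space $\fx_Q=L^2(\Ga_Q,\tau)$ is $\langle\cdot,P^{(k)}\cdot\rangle_0$, where
\begin{equation}\label{gram}
P^{(k)}=(1\otimes P^{(k-1)})(1+U_1+U_1U_2+\cdots+U_1\cdots U_{k-1})
\end{equation}
and $U_p$ applies $e_a\otimes e_b\mapsto q_{ab}\,e_b\otimes e_a$ in positions $p,p+1$. The trace $\tau$ is faithful. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1,\|\cdot\|_2$ for the trace norms.

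Let $l_i,r_i$ be the left and right creation operators, so that right multiplication by $X_i$ is $r_i+r_i^*$. With $\Xi_ie_w=\big(\prod_{a\in w}q_{ia}\big)e_w$, the product being taken with multiplicity, we have
\begin{equation}\label{fock}
\Big\|\sum_il_il_i^*\Big\|\le\frac1{1-q_\infty},\qquad [l_i,r_j]=0,\qquad [l_i^*,r_j]=\de_{i=j}\Xi_i .
\end{equation}
Let $W(\xi)$ be the Wick word of $\xi$. For $w$ of length $k$, its normal form is
\begin{equation}\label{normal}
W(e_w)=\sum_{A\subset\{1,\dots,k\}}\phi_A(w)\prod_{p\in A}l_{w_p}\prod_{p\notin A}l^*_{w_p},\qquad|\phi_A(w)|\le1 .
\end{equation}
For $\xi$ of degree $k$ we have
\begin{equation}\label{haag}
\|W(\xi)\|\le C^k\|\xi\|_0\qquad\text{and}\qquad\|W(\xi)\|\le C(k+1)\|W(\xi)\|_2,
\end{equation}
where $C$ depends only on an upper bound for $q_\infty$. The first inequality follows from \eqref{fock} and \eqref{normal}. The second is the Haagerup--Bo\.zejko inequality \cite{Boz}; see \cite{Nou} for Yang--Baxter deformations, which include ours.

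\subsection{Products of Wick words}

Draw a partial pairing $\si$ of points on a line with arcs for the pairs and vertical rays for the unpaired points. Let $\crs(\si)$ be the number of crossings. Define $[\si]e_w$ to be zero unless paired letters agree. If they agree, delete them and multiply by $q_{ab}$ for each crossing of strings labelled $a$ and $b$. Then
\begin{equation}\label{wick}
W(\xi_1)\cdots W(\xi_p)=\sum_\si W\big([\si](\xi_1\otimes\cdots\otimes\xi_p)\big),
\end{equation}
where $\si$ has no pair inside a single factor (\emph{cf.} \cite{EP}). Taking the trace of a product of generators gives the usual moment formula.

For $p\le3$, Cauchy--Schwarz bounds the $\|\cdot\|_0$-norm of the term $\si$ by $q_\infty^{\crs(\si)}\prod\|\xi_a\|_0$. This remains true if all coefficients and weights are replaced by their absolute values. Moreover, for $0<t<1$ and uniformly in the degrees,
\begin{equation}\label{count}
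\sum_{\si\text{ with }k\text{ pairs}}t^{\crs(\si)}\le(k+1)(1-t)^{-3k}.
\end{equation}
Indeed, for two factors, the choice of the paired positions on the left, the choice on the right, and the matching each contribute at most $(1-t)^{-k}$. For three factors, multiply twice.

\subsection{The free malleable deformation}\label{malleable}

Let $N=L(\fz_\infty)$ and $\tilde N=N*N$, and identify $N$ with the first copy. Rotating one semicircular generating system into the other gives a pointwise $\|\cdot\|_2$-continuous flow $(\vartheta_t)$ on $\tilde N$ such that $\vartheta_{\pi/2}(N)$ is the second copy. Changing the sign of the second system gives an automorphism $\iota$ with $\iota|_N=\mathrm{id}$ and $\iota\vartheta_t=\vartheta_{-t}\iota$; see \cite{IPP,Pop}.

For any tracial free product $M*B$, the $M$-$M$ bimodule $L^2(M*B)\ominus L^2(M)$ and the $M$-$B$ bimodule $L^2(M*B)$ are multiples of the coarse bimodule, provided in the second case that $M$ and $B$ are diffuse. This follows by decomposing into reduced words.

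\section{Construction of transport}

Throughout this section $C$ denotes universal constants. The main step is the following.

\begin{prop}\label{onestep}
There is a universal $\theta>0$ with the following property. Let $Q$ be an array on a finite set $J\sqcup\{n\}$ such that
\begin{equation}\label{small}
q_\infty\le\theta\qquad\text{and}\qquad\sum_{j\in J}q_{nj}^2\le\theta^2 .
\end{equation}
Then $A_Q$ is generated by $(X_j)_{j\in J}$ and a standard semicircular element that is free from $(X_j)_{j\in J}$.
\end{prop}

Assume \eqref{small} with $\theta\le\frac13$. For $t\in[0,1]$, multiply the $n$-th row and column of $Q$ by $t$, the diagonal entry once. Let $X^t$ be the resulting variables, and $\tau_t$ their law on polynomials in indeterminates $T_a$, $a\in J\sqcup\{n\}$. At $t=0$ the $n$-th variable is semicircular and free from the others. We write $\partial$ for the free difference quotient with respect to $T_n$, and $(a\otimes b)\#c=acb$.

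\subsection{The diagram formalism}

A \emph{diagram} is a finite system of curves in general position in a disc. Each curve is closed or has both ends on the boundary, and is coloured black or white. We require that
\begin{itemize}
\item one end of a black curve is distinguished as the \emph{root};
\item every white curve crosses a black curve.
\end{itemize}
The \emph{degree} $k$ is the number of ends other than the root, and $\crs$ is the number of crossings. A labelling $\lambda$ assigns $n$ to each black curve and an element of $J$ to each white curve. Reading the ends in order, starting after the root, gives a word $w(\lambda)$. A \emph{diagram polynomial} is a polynomial
\[
p=\sum_\lambda\phi(\lambda)\,T_{w(\lambda)},\qquad|\phi(\lambda)|\le\prod_{\text{crossings}}|q_{ab}|,
\]
where $a,b$ are the labels of the two strands at a crossing.

\begin{lemma}\label{diagram}
The coefficients of $p$ have $\ell^2$-norm at most $\theta^{\crs}$. There is a universal $R\ge1$ such that $\|p(X^t)\|\le\theta^{\crs}R^k$ for all $t\in[0,1]$.
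\end{lemma}
\begin{proof}
Suppose a white curve crosses black curves $a\ge1$ times. If it is open, its label is read off from the word, and it contributes $(\sum_j|q_{nj}|^{2a})^{1/2}\le\theta^a$. If it is closed, then $a$ is even, because no curve ends inside the disc. Its label is then summed over, and it contributes $\sum_j|q_{nj}|^a\le\theta^a$. Every other crossing contributes at most $\theta$. This proves the first claim.

For the second, expand the monomials by \eqref{wick}. The term $\si$ vanishes if $\si$ joins different colours. Otherwise it is the Wick word of a tensor attached to the diagram obtained by drawing $\si$ outside the disc. That diagram has $\crs+\crs(\si)$ crossings. Now use the first claim, \eqref{haag}, and $\sum_\si\theta^{\crs(\si)}\le C^k$.
\end{proof}

For $r\ge R$, let $\ps^{(r)}$ be the space of formal power series $f=\sum_\nu c_\nu p_\nu$, where the $p_\nu$ are diagram polynomials and
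\[
\sum_\nu|c_\nu|\,\theta^{\crs_\nu}r^{k_\nu}<\infty .
\]
Let $\|f\|_r$ be the infimum of these sums. By Lemma \ref{diagram}, $\ps^{(r)}$ is a Banach space and $\|f(X^t)\|\le\|f\|_r$. Reflection of diagrams shows that the adjoint is isometric, and $\|T_n\|_r\le r$.

Write $f\circ g$ for the result of substituting $g$ for $T_n$ in $f$. This amounts to gluing diagrams by their roots to black ends, which adds the crossing numbers. Hence, if $r\le r'$ and $\|g\|_r,\|h\|_r\le r'$,
\begin{equation}\label{compose}
\|f\circ g\|_r\le\|f\|_{r'},\qquad\|f\circ g-f\circ h\|_r\le\frac{\|f\|_{2r'}}{r'}\|g-h\|_r .
\end{equation}

\subsection{The vector field}

\begin{lemma}\label{field}
If $\theta$ is small enough, there is a continuous path of self-adjoint elements $V_t\in\ps^{(8R)}$, with $\|V_t\|_{8R}\le1$, such that for every polynomial $p$
\begin{equation}\label{continuity}
\frac d{dt}\tau_t(p)=\tau_t(\partial p\#V_t).
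\end{equation}
\end{lemma}
\begin{proof}
In the moment formula, differentiating in $t$ counts the crossings that involve a string labelled $n$. Share each such crossing equally among the ends of the $n$-strings involved. An end receives $\frac12$ from a crossing with a $J$-string and $\frac14$ from a crossing with an $n$-string.

Accordingly, let $\Theta_t$ be the map that kills constants and multiplies $W(e_w)$ by
\[
\Big(\frac{m_J}2+\frac{m_n}4\Big)\,t^{m_J+m_n-1}\prod_{a\in w}q_{na},
\]
where $w$ has $m_J$ letters in $J$ and $m_n$ letters $n$. Define $F_t(y)=\sum\tau_t(a\,\Theta_tb)$, where $\partial y=\sum a\otimes b$. Rotating each end of an $n$-string to the front gives
\[
\frac d{dt}\tau_t(p)=\sum_{p=AT_nB}F_t(BA)
\]
for monomials $p$. So we need $V_t$ with $\tau_t(V_ty)=F_t(y)$ for all polynomials $y$. Take $V_t=\sum_kW(v_k)$, where $v_k$ is the reversal of $(P^{(k)})^{-1}f_k$ and $f_k=\sum_{|w|=k}F_t(W(e_w))e_w$. Each $W(v_k)$ is self-adjoint because $F_t(y^*)=\overline{F_t(y)}$. It remains to expand this series in diagrams.

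Adjoin a duplicate $n'$ of the index $n$. Differentiating the rotations of the $(e_n,e_{n'})$-plane gives
\[
\partial W(e_w)\#X_{n'}=\sum_{w=unv}W(e_{un'v}).
\]
By \eqref{wick}, $W(e_u)X_{n'}W(e_v)=W((1+\mathcal M)e_{un'v})$, where $\mathcal M$ sums over the nonempty partial matchings of $u$ with $v$. The operator $\mathcal M$ is locally nilpotent, so $\partial W(e_w)$ is obtained by applying $\sum_r(-\mathcal M)^r$ to the tensors $e_{un'v}$.

To evaluate $F_t$, we finally match all the remaining letters on the left with those on the right. Thus $f_k=0$ unless $k=2m+1$ with $m\ge1$. In that case $f_k$ is a combination of diagrams in which the root is joined to the middle end, and the other $m$ curves all cross the root curve. By \eqref{count}, the total weight $\sum|c_\nu|\theta^{\crs_\nu}$ of this combination is at most $(C\theta)^m$.

Inverting \eqref{gram} by Neumann series expresses $(P^{(k)})^{-1}$ through crossings, with total weight at most $2^k$. The recursion $W(e_a\otimes\xi)=X_aW(\xi)-W(l_a^*\xi)$ converts Wick words into monomials through crossings and caps, with total weight at most $3^k$. Neither operation destroys a crossing between a white and a black curve. Therefore
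\[
\|V_t\|_{8R}\le\sum_{m\ge1}(C\theta)^m(48R)^{2m+1},
\]
which is at most $1$ for small $\theta$. Each term depends on $t$ only through a nonnegative power of $t$, so $V_t$ is continuous.
\end{proof}

\subsection{Isomorphism results}

\begin{proof}[Proof of Proposition \ref{onestep}]
For $r\in\{R,2R\}$, by \eqref{compose} the map $g\mapsto V_t\circ g$ is Lipschitz and bounded by $1$ on the ball $\|g-T_n\|_r\le R$. Hence
\[
\partial_tf_{s,t}=V_t\circ f_{s,t},\qquad f_{s,s}=T_n
\]
has a unique solution for $s,t\in[0,1]$. It is self-adjoint and satisfies $\|f_{s,t}-T_n\|_r\le1$. By uniqueness, $f_{s,t}\circ f_{u,s}=f_{u,t}$ in $\ps^{(R)}$. Since $f_{s,t}\in\ps^{(2R)}$, this gives $\partial_sf_{s,t}=-\partial f_{s,t}\#V_s$ in $\ps^{(R)}$.

Let $p$ be a polynomial. By Lemma \ref{diagram}, \eqref{continuity} extends term by term to $p\circ g$ for $g\in\ps^{(2R)}$. The chain rule then gives $\partial_s\tau_s(p\circ f_{s,t})=0$, that is,
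\[
\tau_s(p\circ f_{s,t})=\tau_t(p).
\]
So $S=f_{1,0}(X^1)\in A_Q$ has, jointly with $(X_j)_{j\in J}$, the law $\tau_0$. Because the traces are faithful, $f_{0,1}$ converges in norm at $((X_j)_{j\in J},S)$. Its value there is $(f_{0,1}\circ f_{1,0})(X^1)=X_n$.
\end{proof}

The next argument is a weighted form of the colouring number argument of Erd\H os and Hajnal \cite{EH}.

\begin{proof}[Proof of Theorem \ref{thmiso}]
Put $\rho=\rho(Q)$, $w(S)=\sum_{\{i,j\}\subset S,\,i\ne j}q_{ij}^2$ and $w(v,S)=\sum_{j\in S}q_{vj}^2$. Then $w(S)\le\rho|S|/2$ for every finite $S$.

Call a finite set $S$ \emph{closed} if $w(v,S)\le\rho$ for all $v\notin S$. Adding to $S$ an index $v$ with $w(v,S)>\rho$ increases the nonpositive number $w(S)-\rho|S|/2$ by more than $\rho/2$. Hence every finite set lies in a closed one, and we can exhaust the index set by closed sets $\emptyset=S_0\subset S_1\subset\cdots$.

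Every nonempty finite set $S$ contains some $v$ with $w(v,S\setminus\{v\})\le\rho$. Use this repeatedly to order each $S_{k+1}\setminus S_k$, from its last element to its first. We obtain an enumeration of the indices with $\sum_{j<n}q_{nj}^2\le2\rho$ for every $n$. Also $q_\infty^2\le\rho$.

If $2\rho\le\theta^2$, Proposition \ref{onestep} gives standard semicircular elements $Y_n$, each free from $X_1,\dots,X_{n-1}$, with $C^*(1,X_1,\dots,X_n)=C^*(1,X_1,\dots,X_{n-1},Y_n)$. Then $(Y_n)$ is a free semicircular system generating $A_Q$.
\end{proof}

\section{Approximate relations for dense arrays}

In Sections 4 and 5, $C$ denotes constants depending only on $q_\infty$. We fix a finite set $I_0$ of indices and put
\[
L=\log|I_0|,\qquad\ep=L^{-a}.
\]
We write $x\lesssim y$ if $x\le L^by$ for an absolute constant $b$ that does not depend on $a$. The absolute constant $a$ is chosen large compared with the finitely many exponents $b$ that occur. We assume that $L$ is large in terms of $a$ and $q_\infty$, and that
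\begin{equation}\label{dense}
\rho(I_0)\ge\ep^{-500}.
\end{equation}

\subsection{Reduction to an expander}

Given $I\subset I_0$ and symmetric coefficients $c_{ij}\in\{0,q_{ij}\}$ with $c_{ii}=0$, put
\[
d_i=\sum_{j\in I}c_{ij}^2,\quad D=\min_id_i,\quad P_{ij}=\frac{c_{ij}^2}{d_i},\quad\pi_i=\frac{d_i}{\sum_jd_j},\quad K=\max_{i,j}\frac{|c_{ij}|}{d_i\pi_j}.
\]
The Markov matrix $P$ is reversible with respect to $\pi$. When $D\ge1$ we have
\begin{equation}\label{Kbound}
P_{ij}\le|c_{ij}|/d_i\le K\pi_j,\qquad P_{ij},\pi_j\le1/D,\qquad1\le K\le|I|^2/D^2 .
\end{equation}

\begin{lemma}\label{expander}
One can choose $(I,c)$ so that $D\ge\ep^{-2}$, the gap between $1$ and the second largest eigenvalue of $P$ is at least $L^{-3}$, and one of the following holds:
\begin{enumerate}
\item[(A)] $\sum_jP_{ij}q_{jk}^2\le\ep^2$ for all distinct $i,k\in I$;
\item[(B)] $K\le\ep^{-7}$ and $D\ge\ep^{-200}$.
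\end{enumerate}
\end{lemma}
\begin{proof}
We first recall how to extract an expander (\emph{cf.} \cite{KS}). Consider a weighted graph on a subset $V$ of $I_0$, and let $w(S)$ be the total weight of the edges inside $S$. Choose $I\subset V$ maximizing $\mu=w(I)/(|I|\log2|I|)$. If $S\subset I$ and $|S|\le|I|/2$, maximality shows that the edges from $S$ to $I\setminus S$ have weight at least $\mu|S|\log2$, while $w(S)\le2L\mu|S|$. So the conductance is at least $1/(CL)$, and Cheeger's inequality \cite{Chu} gives the gap. Taking $|S|=1$ gives
\begin{equation}\label{mindeg}
D\ge w(V)/(3L|V|).
\end{equation}

Now use the weights $w_{ij}=q_{ij}^2$ for $i\ne j$, and $w_{ii}=0$. By repeatedly deleting vertices of small degree from $I_0$, we may assume that all weighted degrees $\Delta_i$ are at least $\ep^{-500}/4$. Call $k\ne i$ a \emph{twin} of $i$ if $\sum_jw_{ij}q_{jk}^2\ge\ep^3\Delta_i$. Put $T=\lceil\ep^{-210}\rceil$.

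Suppose some $i$ has $T$ twins $k_1,\dots,k_T$. The indices $j$ with $\sum_pq_{jk_p}^2\ge\ep^3T/2$ carry $w_{i\cdot}$-mass at least $\ep^3\Delta_i/2\ge T$, so there are at least $T$ of them. Together with the twins, $T$ of them form a set $V$ with $|V|\le2T$ and $w(V)\ge\ep^3T^2/8$. Extract an expander from $V$. Then \eqref{mindeg} and \eqref{Kbound} give (B).

Suppose instead that every vertex has fewer than $T$ twins, and let $w_0$ be the total weight. Call an edge \emph{good} if neither end is a twin of the other. Good edges carry weight at least $w_0/2$. Choose a bipartition that cuts half of this weight, and split both sides by the dyadic size of $\Delta_i$. We find disjoint sets $A,B$, with degrees in $[\Delta_A,2\Delta_A)$ and $[\Delta_B,2\Delta_B)$ respectively and $\Delta_A\le\Delta_B$, joined by good edges of weight at least $w_0/(16L^2)$. Put $c_{ij}=q_{ij}$ on the edges between $A$ and $B$, and $c_{ij}=0$ elsewhere.

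Let $p=1/(4T)$. Select the vertices of $B$ with probability $p$ and those of $A$ with probability $p\Delta_A/\Delta_B$, independently. Then discard every selected vertex that has a selected twin. A good edge between $A$ and $B$ survives with probability at least $p^2\Delta_A/(2\Delta_B)$. The expected number of selected vertices is at most $4pw_0/\Delta_B$.

If $k\ne i$ is not a twin of $i$, the sum of $c_{ij}^2q_{jk}^2$ over the selected $j$ has mean at most $2\ep^3p\Delta_A$, and its terms lie in $[0,1]$. By Chernoff's bound, all these sums are at most $12\ep^3p\Delta_A$ outside an event of probability $e^{-L^2}$. That event contributes negligibly to the expected weight, which is at least $1$. So some outcome $V$ satisfies these bounds and has $w(V)/|V|\ge p\Delta_A/(256L^2)$. Extracting an expander from $V$ gives $D\ge p\Delta_A/L^4$, and (A) follows.
\end{proof}

We fix such a pair $(I,c)$ from now on.

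\subsection{Various norms}

A \emph{family} is a tuple $x=(x_i)_{i\in I}$. Products and adjoints of families are taken entrywise, and single elements are regarded as constant families. Put
\[
(Px)_i=\sum_jP_{ij}x_j,\qquad\Pi x=\sum_j\pi_jx_j,\qquad(lx)_i=l_ix_i,
\]
and define $l^*x$, $rx$, $r^*x$, $\Xi x$ like $lx$. Let $G$ be the inverse of $1-P$ on $\ker\Pi$, extended by zero on constants.

The norm of $G$ on $\ell^2(\pi)$ is $\lesssim1$. So are its absolute row sums. Indeed $G=\frac12\sum_k(\tilde P^k-\Pi)$ with $\tilde P=(1+P)/2$, and the $k$-th term has absolute row sums at most $\min\{2,|I|(1-L^{-3}/2)^k\}$.

For $\alpha_j,\beta_j\ge0$, Cauchy--Schwarz gives
\begin{equation}\label{CS}
\sum_j\frac{|c_{ij}|}{d_i}\alpha_j\beta_j\le\Big(\frac1{Dd_i}\sum_jd_j\alpha_j^2\Big)^{1/2}\Big(\sum_jP_{ij}\beta_j^2\Big)^{1/2}.
\end{equation}
In particular, if $\sum_i\alpha_j(i)^2\le\gamma_j^2$ for each $j$, then
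\begin{equation}\label{CS2}
\sum_i\pi_i\Big(\sum_j\frac{|c_{ij}|}{d_i}\alpha_j(i)\Big)^2\le\frac1D\sum_j\pi_j\gamma_j^2 .
\end{equation}

In the rest of this section, families consist of polynomials in $(X_i)_{i\in I}$, which we identify with tensors through $W$. Let $x^m$ be the part of $x$ supported on the words that contain the letter $m$. For a homogeneous family put
\[
[x]=\max_i\|x_i\|_0+\max_m\Big(\sum_i\frac{d_i}{d_m}\|x_i^m\|_0^2\Big)^{1/2}.
\]
The second term limits the influence of any one letter on the family. In general put $|x|=\sum_kR^k[x_{(k)}]$, where $x_{(k)}$ is the part of degree $k$ and $R$ is now a large constant depending on $q_\infty$. Note that $|X|=2R$.

A word of a product contains $m$ only if it comes from a word containing $m$ in one of the factors. So \eqref{wick}, \eqref{count} and \eqref{haag} give
\begin{equation}\label{banach}
|xy|\le C|x||y|,\qquad\|x_i\|\le\sum_k(R/2)^k\|x_{(k),i}\|_0 .
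\end{equation}
For the same reason $l,l^*,r,r^*$ are bounded for $|\cdot|$. The maps $P$ and $\Pi$ are contractions, and $|Gx|\lesssim|x|$.

Call $x$ \emph{even} if every letter occurs an even number of times in each word of each $x_i$. Call it \emph{odd} if the same holds except that $i$ occurs an odd number of times in each word of $x_i$.

\subsection{The technical estimates}

All families in this subsection have degree at most $4L^2$.

\begin{lemma}\label{averages}
The families $P(lx)$ and $((Px)_i^i)_{i\in I}$ have norm $\lesssim D^{-1/2}|x|$. In case \textup{(A)}, $|P(\Xi x)|\lesssim\ep|x|$ whenever $x$ has no constant terms.
\end{lemma}
\begin{proof}
The tensors $l_jx_j$ are orthogonal for $\|\cdot\|_0$, and $P_{ij}^2\le P_{ij}/D$. This gives the first estimate.

For the second, we have $\|(Px)_i^i\|_0\le\sum_jP_{ij}\|x_j^i\|_0$. The first term of $[\cdot]$ is bounded by \eqref{CS}. The second term is bounded by \eqref{CS2} applied to $x^m$, because a word contains at most $4L^2$ letters.

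For the third, treat the words containing $i$ as in the second estimate. Any other word $w$ contains a letter $k\ne i$. By Cauchy--Schwarz and (A), its coefficient in $P(\Xi x)_i$ is at most $\ep(\sum_jP_{ij}|x_j(w)|^2)^{1/2}$ in absolute value.
\end{proof}

Define
\[
\Phi(x,y,z)_i=\sum_j\frac{c_{ij}}{d_i}\,x_jy_iz_j .
\]
The coefficients here need not be absolutely summable with a useful bound, since the $q_{ij}$ may be very small. For odd $x$ and $y$, mark the first $j$ in each word of $x_j$ and the first $i$ in each word of $y_i$, and expand by \eqref{wick}. Let $\Phi^0$ be the sum of the terms in which the marked $j$ is paired with a letter of $z_j$ and the marked $i$ is unpaired.

\begin{lemma}\label{trilinear}
Let $x,y,z$ be odd families. Then
\[
|\Phi^0(x,y,z)|\lesssim|x||y||z|,\qquad|(\Phi-\Phi^0)(x,y,z)|\lesssim D^{-1/2}|x||y||z| .
\]
Moreover, for any Hilbert space $H$ on which $A_Q$ acts, the operator $\xi\mapsto\Phi(x,y,\xi)$ on $\ell^2(\pi;H)$ has norm $\lesssim|x||y|$.
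\end{lemma}
\begin{proof}
Take $x,y,z$ homogeneous, and fix the pairing $\si$ and the two marked positions. There are $\lesssim1$ choices for these positions. Put $t=\max\{q_\infty,\frac12\}$. The resulting part of $\Phi(x,y,z)_i$ has $\|\cdot\|_0$-norm at most $2t^{\crs(\si)}\|y_i\|_0$ times one of the following quantities.
\begin{enumerate}
\item[(a)] If the marked $j$ is unpaired, the terms for different $j$ are orthogonal. If it is paired with a position of $y_i$, the terms for different $j$ involve disjoint parts of $y_i$. In both cases we get
\[
D^{-1/2}\Big(\sum_jP_{ij}\|x_j\|_0^2\|z_j\|_0^2\Big)^{1/2}.
\]
\item[(b)] In $\Phi^0$ the two marked strings cross, which supplies a factor $q_{ij}$. We get $\sum_jP_{ij}\|x_j\|_0\|z_j\|_0$.
\item[(c)] Otherwise the marked $i$ is paired, say with a position of $x_j$. Let $x_j^{(i)}$ be the part of $x_j$ having the letter $i$ in that position. We get
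\[
\sum_j\frac{|c_{ij}|}{d_i}\|x_j^{(i)}\|_0\|z_j\|_0 .
\]
If the position belongs to $z_j$, exchange the roles of $x$ and $z$.
\end{enumerate}
Note that $\|x_j^{(i)}\|_0\le\|x_j^i\|_0$ and $\sum_i\|x_j^{(i)}\|_0^2\le\|x_j\|_0^2$.

Using \eqref{CS} for (c), we see that (a) and (c) are at most $D^{-1/2}[x][z]$ and that (b) is at most $[x][z]$, uniformly in $i$. The same bounds hold for the $\ell^2(\pi)$-norm in $i$, with either $[x]$ or $[z]$ replaced by the $\ell^2(\pi;\|\cdot\|_0)$-norm of that family. For (a) and (b) this follows from the invariance of $\pi$. For (c) as displayed, use \eqref{CS} when $z$ is measured in $\ell^2(\pi)$, and \eqref{CS2} when $x$ is.

The uniform bounds control the first term of $[\cdot]$. To control the second, replace in turn $x$, $y$, $z$ by $x^m$, $y^m$, $z^m$, and measure that family in $\ell^2(\pi)$. Summing over $\si$ by \eqref{count} proves the first two claims.

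These bounds use neither the parity nor the degree of $z$. Also, the shift in degree depends only on the degrees of $x,y$ and on the number of pairs. So the matrix $\mathbf T=(c_{ij}x_jy_i/d_i)$ acts with norm $\lesssim|x||y|$ on families of arbitrary tensors normed by $\ell^2(\pi;\|\cdot\|_0)$. Its adjoint as a matrix over $A_Q$, relative to $\pi$, is $\mathbf T^*=(c_{ij}y_j^*x_i^*/d_i)$, which obeys the same bound. Reading off vacuum coefficients gives
\[
\big((\operatorname{Tr}\otimes\tau)(\mathbf T^*\mathbf T)^k\big)^{1/2k}\lesssim|I|^{1/2k}|x||y|
\]
uniformly in $k$. Since the trace is faithful, letting $k\to\infty$ proves the last claim.
\end{proof}

\subsection{Correcting the relation}

Lemma \ref{trilinear} shows that $\Phi(X,X,X)$ is close to $X$, because $\Phi^0(X,X,X)=X$. For a self-adjoint family $Z$, an element $\La$ and real numbers $s_i$, define
\begin{align*}
F_i&=\Phi(Z,Z,Z)_i+\La Z_i+Z_i\La^*-(1+s_i)Z_i\qquad(i\in I),\\
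F_\bullet&=\Pi(Z^2)-\tau(\Pi(Z^2)).
\end{align*}
Put $\de=(\ep/K)^{10}$.

\begin{prop}\label{well}
There are a self-adjoint odd family $Z$, an even element $\La$, both of degree at most $2L^2$, and real numbers $s_i$, such that
\[
|Z-X|+|\La|+\max_i|s_i|\lesssim\ep\qquad\text{and}\qquad\|F_\bullet\|,\ \|F_i\|\le\ep\de\quad(i\in I).
\]
\end{prop}
\begin{proof}
At $(Z,\La,s)=(X,0,0)$, Lemmas \ref{averages} and \ref{trilinear} give $|F|\lesssim D^{-1/2}$. In case (B) this suffices, since $D^{-1/2}\le\ep^{100}$ and $\ep\de\ge\ep^{81}$.

Assume (A), and put $n=\lfloor L^2\rfloor$. Write $Z=X+v$, where $v$ is odd and self-adjoint, with components of degree between $3$ and $n+1$. We first construct an approximate right inverse of the linearization $\dot F$ of $F$ at $(X,0,0)$. Below, $\approx$ means equality up to an error of norm $\lesssim\ep$ times the norm of the data.

By Lemma \ref{averages}, any family $\gamma$ in the range of $P$, in particular any constant one, satisfies $(\gamma_i^i)_i\approx0$. Hence $l^*\gamma\approx r^*\gamma\approx0$. Put $\kx_i=\sum_jc_{ij}\Xi_j/d_i$. Then
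\[
\Phi^0(X,X,v)=lPl^*v,\qquad\Phi^0(X,v,X)=\kx v,\qquad\Phi(v,X,X)=\Phi(X,X,v)^* .
\]
Therefore
\begin{align*}
(\dot F_i)_i&\approx(\kx-1)v+l(Pl^*v+\La^*)+r(Pr^*v+\La)-sX,\\
\dot F_\bullet&\approx\Pi l^*v+\Pi r^*v .
\end{align*}
On an odd word of degree at least $3$, the operator $\kx_i$ acts as a scalar in $[0,q_\infty^2]$. By (A), this scalar is at most $\ep^2$ if the word contains a letter other than $i$.

Let $f$ be a self-adjoint odd family and $g$ a self-adjoint even element of trace zero, both of degree at most $n$. Write $f=-sX+f_1$, where $f_1$ has only components of degree at least $3$. This defines $s$. Put
\begin{gather*}
f_2=(1-\kx)^{-1}f_1,\qquad h=l^*f_2,\qquad\La=(\Pi h)^*,\qquad\alpha=\tfrac12g-Gh,\\
\gamma=P\alpha+\Pi h=\alpha+h,\qquad v=-f_2+l\gamma+r\gamma^* .
\end{gather*}
This defines a real linear map $\mathcal S(f,g)=(v,\La,s)$ of norm $\lesssim1$.

The family $\gamma$ is even, has no constant terms, and lies in the range of $P$. So $\kx l\gamma\approx\kx r\gamma^*\approx0$. By \eqref{qcomm} and \eqref{fock}, $l^*l\gamma\approx\gamma$ and $l^*r\gamma^*\approx\Xi\gamma^*$. Lemma \ref{averages} now gives
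\[
Pl^*v\approx P(\gamma-h)=P\alpha,
\]
and by taking adjoints $Pr^*v\approx P\alpha^*$. Consequently
\[
(\dot F_i)_i\approx(f_1-l\gamma-r\gamma^*)+l\gamma+r\gamma^*-sX=f,\qquad\dot F_\bullet\approx\Pi\alpha+\Pi\alpha^*=g .
\]

Let $F_{\le n}$ be the part of $F$ of degree at most $n$, and consider the map
\[
u=(f,g)\longmapsto u-F_{\le n}\big((X,0,0)+\mathcal Su\big).
\]
The quadratic and cubic terms of $F$ have norm $\lesssim1$, by \eqref{banach} and Lemma \ref{trilinear}. So on the ball of radius $\ep^{1/2}$ this map has Lipschitz constant $\lesssim\ep^{1/2}$, and its value at $0$ has norm $\lesssim\ep$. It therefore has a fixed point, of norm $\lesssim\ep$.

At that point $F_{\le n}=0$ and $|F|\le1$. By \eqref{banach}, each entry of $F$ has operator norm at most $2^{-n}$. This is less than $\ep\de$, because $K\le e^{2L}$.
\end{proof}

\section{Application to the isomorphism problem}

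Keep the data of Section 4, including $(Z,\La,s)$ from Proposition \ref{well}. Let $N=\Ga_Q*B$ and $\tilde N=N*N$, where $B$ is a tracial von Neumann algebra. Families now take values in $L^2(\tilde N)$, and $\|\xi\|_\pi^2=\sum_i\pi_i\|\xi_i\|_2^2$.

\subsection{Bounds on the bimodule}

As a $\Ga_Q$-bimodule, $L^2(\tilde N)$ is the direct sum of $\fx_Q$ and copies of $\fx_Q\otimes\fx_Q$. On each copy, let $l_i$ act on the left leg, $r_i$ on the right leg, and $\Xi_i$ as zero. Then \eqref{fock} holds on $L^2(\tilde N)$.

Let $E$ be the projection onto the tensors of degree at most $L^4$ in $\fx_Q$. By the second inequality in \eqref{haag}, its dual, and $E^2=E$,
\begin{equation}\label{ultra}
E\eta\in N\qquad\text{and}\qquad\|E\eta\|\lesssim\|\eta\|_1 .
\end{equation}

\begin{lemma}\label{linear}
Let $\xi$ be a family and $\eta\in L^2(\tilde N)$.
\begin{enumerate}
\item[(i)] $\|\Phi(Z,Z,\xi)-ZP(Z\xi)\|_\pi\lesssim\ep\|\xi\|_\pi$.
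\item[(ii)] $\|P((Z^2-1)P\xi)\|_\pi\lesssim\ep\|\xi\|_\pi$.
\item[(iii)] If $E\xi=0$, then $\|P(Z(P\xi)Z)\|_\pi\lesssim\ep\|\xi\|_\pi$.
\item[(iv)] If $E\eta=0$ and $|t_j|\le|c_{ij}|/d_i$ for some $i$ and all $j$, then $\|\sum_jt_jZ_j\eta Z_j\|_2\lesssim\ep\|\eta\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i)--(iii) we may replace $Z$ by $X$, using \eqref{banach} and the last part of Lemma \ref{trilinear}. By \eqref{fock} and $P_{ij}\le1/D$, the operator $Pl$ and its adjoint $l^*P$ satisfy
\begin{equation}\label{Pl}
\|Pl\|=\|l^*P\|\le CD^{-1/2}\le C\ep .
\end{equation}

For (i), write $X_jX_i=l_jX_i+q_{ij}l_il_j^*+l_j^*l_i^*$ for $i\ne j$. In $\Phi(X,X,\xi)$ the first term contributes at most $CD^{-1/2}\|\xi\|_\pi$, by \eqref{fock}. So does the third, by \eqref{CS2} with $\alpha_j(i)=\|l_i^*\xi_j\|_2$. The second term gives $lPl^*\xi$, which is within $C\ep\|\xi\|_\pi$ of $XP(X\xi)$ by \eqref{Pl}.

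For (ii), every term in the normal form of $X_j^2-1$ begins with $l_j$ or ends with $l_j^*$. For (iii), use
\[
X_j\gamma X_j=l_j(\gamma X_j)+(l_j^*\gamma)X_j+\Xi_j\gamma
\]
together with \eqref{Pl} and $\|\Xi_j(1-E)\|\le q_\infty^{L^4}$.

For (iv), expand $Z_j$ by \eqref{normal} and write $Z_j=A_j+B_j$. Here $A_j$ collects the terms in which the first $j$ is created, and $B_j$ those in which it is annihilated. The row $(l_{w_1}\cdots l_{w_k})_w$ has norm at most $C^k$, and so does the column $(l^*_{w_1}\cdots l^*_{w_k})_w$. Fix the degree, the marked position and the set $A$ in \eqref{normal}. Then the created word in $A_j$ determines $j$, and so does the annihilated word in $B_j$. Cauchy--Schwarz therefore gives
\[
\Big\|\sum_jA_jA_j^*\Big\|\lesssim1,\qquad\Big\|\sum_jB_j^*B_j\Big\|\lesssim1 .
\]
Since $\sum_j|t_j|^2\le1/D$, both $\sum_jt_jA_j(\eta Z_j)$ and $\sum_jt_j(B_j\eta)Z_j$ have norm $\lesssim\ep\|\eta\|_2$.

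It remains to bound the commutator of $B_j$ with right multiplication by $Z_j$. These two operators are combinations of monomials of length at most $2L^2$ in left and in right operators, respectively. The absolute values of their coefficients sum to at most $e^{CL^3}$. By \eqref{fock}, each term of the commutator contains some $\Xi_k$. When applied to $\eta$, this $\Xi_k$ acts on tensors of degree greater than $L^4-4L^2$, or on the coarse part. So the commutator contributes at most $Ke^{CL^3}q_\infty^{L^4-4L^2}\|\eta\|_2\le\ep\|\eta\|_2$.
\end{proof}

\subsection{Rigidity of the relation}

The next proposition is the core of the proof. A difference that is small in $L^2$ may still have operator norm of order one on a small corner. For that reason we cannot simply linearize the relation, and Steps 1 and 2 deal with this point.

\begin{prop}\label{barrier}
Let $(Z',\La')$ be the image of $(Z,\La)$ under a trace-preserving automorphism of $\tilde N$, and suppose that
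\[
\|Z'-Z\|_\pi+\|\La'-\La\|_2\le\de .
\]
Then there is a unitary $u\in\tilde N$ such that
\[
\|(1-E_N)(uZ'u^*)\|_\pi+\|(1-E_N)(u\La'u^*)\|_2\le\de/4 .
\]
\end{prop}
\begin{proof}
Put $b=Z'-Z$ and $g=\La'-\La$. Their entries have operator norm at most $C$. By taking adjoints and applying the automorphism, Lemma \ref{linear} also holds with left and right exchanged and with $Z'$ in place of $Z$. In the latter case $E$ is replaced by its conjugate, which still satisfies the norm bound in \eqref{ultra}.

The letter $e$ denotes any family with $\|e\|_\pi\lesssim\ep^{1/4}\de$. We write $\xi\equiv0$ if $\xi=y+e$, where $y_i\in N$ and $\max_i\|y_i\|\lesssim K^2\de$. By \eqref{Kbound},
\begin{equation}\label{PK}
\max_i\|(P\xi)_i\|_*\le K\sum_j\pi_j\|\xi_j\|_*
\end{equation}
for any norm $\|\cdot\|_*$. The maps $P$, $\Pi$ and $G$ preserve the relation $\equiv$.

\smallskip
\emph{Step 1: $\Phi(Z,b,Z')=x+e$, where $x_i\in N$ and $\|x_i\|\lesssim K\|b_i\|_2$.}

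Fix $i$ and put $t_j=c_{ij}/d_i$. Cut the spectrum of $b_i$ at $\pm(K/\ep)\|b_i\|_2$ to write $b_i=\eta_1+\eta_2$ with
\[
\|\eta_1\|\le(K/\ep)\|b_i\|_2,\qquad\|\eta_2\|_1\le(\ep/K)\|b_i\|_2 .
\]
We have $\|\sum_jt_jZ_j\eta_1b_j\|_2\le C(K/\ep)K\de\|b_i\|_2\le C\ep\|b_i\|_2$. Put $x_i=\sum_jt_jZ_j(E\eta_1)Z_j$. By \eqref{ultra} and Lemma \ref{linear}(iv), $x_i$ has the required bound, and it differs from $\sum_jt_jZ_j\eta_1Z_j$ by $\lesssim\ep\|b_i\|_2$.

For $\eta_2$, polar decomposition and Cauchy--Schwarz give, for any $\zeta\in L^2(\tilde N)$,
\[
|\tau(\zeta^*Z_j\eta_2Z_j')|\le\tau(Z_j|\eta_2|Z_j|\zeta^*|)^{1/2}\,\tau(Z_j'|\eta_2|Z_j'|\zeta|)^{1/2}.
\]
Splitting $|\eta_2|$ with $E$, and using \eqref{ultra} and Lemma \ref{linear}(iv), we get
\[
\Big\|\sum_j|t_j|Z_j|\eta_2|Z_j\Big\|_2\lesssim\ep\|b_i\|_2+K\|\eta_2\|_1\lesssim\ep\|b_i\|_2 .
\]
The same holds with $Z'$. Cauchy--Schwarz in $j$ then gives $\|\sum_jt_jZ_j\eta_2Z_j'\|_2\lesssim\ep\|b_i\|_2$, which completes the step.

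\smallskip
\emph{Step 2: if $\gamma=P\xi$ with $\max_i\|\xi_i\|\le C$ and $\|\xi\|_\pi\lesssim\de$, then $P(Z\gamma Z)\equiv0$ and $P(Z\gamma Z')\equiv0$.}

The first claim follows by splitting $\xi$ with $E$ and using \eqref{ultra}, \eqref{PK} and Lemma \ref{linear}(iii). It remains to estimate $\omega=P(Z\gamma b)$. Its entries have norm at most $C$, and $\|\omega\|_\pi\lesssim\de$. Since $P$ is self-adjoint on $\ell^2(\pi)$,
\[
\|\omega\|_\pi^2=\sum_j\pi_j\tau\big((P\omega)_j^*Z_j\gamma_jb_j\big)\le\de\,\|(P\omega)^*Z\gamma\|_\pi .
\]
By operator convexity, $\gamma\gamma^*\le P(\xi\xi^*)$ and $(P\omega)(P\omega)^*\le P(\omega\omega^*)$ entrywise. Hence
\[
\|(P\omega)^*Z\gamma\|_\pi^2\le\big\langle P\big(Z\,P(\xi\xi^*)\,Z\big),\ \omega\omega^*\big\rangle_\pi .
\]
Split $\xi\xi^*$ with $E$. By Lemma \ref{linear}(iii), the part $(1-E)(\xi\xi^*)$ contributes $\lesssim\ep\de^2$. By \eqref{ultra} and \eqref{PK}, the entries of $PE(\xi\xi^*)$ have operator norm $\lesssim K\de^2$. Pairing with $\omega\omega^*$ in $L^1$, they contribute $\lesssim K\de^4$. Thus $\|\omega\|_\pi\lesssim\ep^{1/4}\de$.

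\smallskip
\emph{Step 3: an approximate intertwiner.}

Subtract the relations $F_i$ for $(Z,\La)$ from those for $(Z',\La')$. Both have norm at most $\ep\de$, and $\|\La\|,|s_i|\lesssim\ep$. So
\[
b=\Phi(Z,Z,b)+\Phi(Z,b,Z')+\Phi(b,Z',Z')+gZ'+Zg^*+e .
\]
Put $\alpha=P(Zb)+g^*$ and $\beta=P(bZ')+g$. Step 2 applies to both. By Lemma \ref{linear}(i) and Step 1,
\begin{equation}\label{beq}
b=Z\alpha+\beta Z'+x+e .
\end{equation}
Multiply \eqref{beq} by $Z$ on the left and apply $P$. Then Lemma \ref{linear}(ii), Step 2 and \eqref{PK} give $\alpha-g^*\equiv P\alpha$. Multiplying by $Z'$ on the right instead gives $\beta-g\equiv P\beta$. Here we also use $P(xZ')=P(xZ)+P(xb)$ and $\|P(xb)\|_\pi\lesssim K^2\de^2$.

Applying $\Pi$ shows that $g\equiv0$. Applying $G$ then shows that $\alpha\equiv\Pi\alpha$ and $\beta\equiv\Pi\beta$. The relation $F_\bullet$ gives $\|\Pi(Zb+bZ')\|_2\le2\ep\de$, so $\Pi\beta\equiv-\Pi\alpha$.

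Put $z=1+\Pi\alpha$. Then $\|z\|\le C$ and $\|z-1\|_2\lesssim\de$. Substituting in \eqref{beq}, we obtain
\begin{equation}\label{inter}
zZ'-Zz=\tilde x+e,\qquad\tilde x_i\in N,\qquad\Big(\sum_i\pi_i\|\tilde x_i\|^2\Big)^{1/2}\lesssim K^2\de .
\end{equation}
In this substitution, a term $yZ'$ with $y_i\in N$ and $\max_i\|y_i\|\lesssim K^2\de$ was replaced by $yZ$, at a cost $\lesssim K^2\de^2$.

\smallskip
\emph{Step 4: the unitary.}

Let $h=zz^*$. From \eqref{inter} and $\|z-1\|_2\lesssim\de$ we get $Zh-hZ=\tilde x^*-\tilde x+e$. Multiply by $Z$ on the left and apply $\Pi$:
\[
\Pi(Z^2)(h-1)-\Pi(Z(h-1)Z)\equiv0 .
\]
By Lemma \ref{linear}(ii) and Step 2, it follows that $h-1\equiv0$. So $h=k^2+e$ for some positive $k\in N$ with $\|k-1\|\lesssim K^2\de$. In particular $k\ge\frac12$. The identity
\[
h^{1/2}(h^{1/2}-k)+(h^{1/2}-k)k=h-k^2
\]
then gives $\|h^{1/2}-k\|_2\le2\|h-k^2\|_2$.

Write $z=h^{1/2}u$ with $u$ unitary. Then $z=ku+e$ and $\|u-1\|_2\lesssim\de$. Now \eqref{inter} becomes
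\[
uZ'u^*=k^{-1}Zk+k^{-1}\tilde x+e,
\]
and the first two terms on the right lie in $N$. Also
\[
u\La'u^*=\La+[u-1,\La]u^*+ugu^* .
\]
Since $\|\La\|\lesssim\ep$ and $g\equiv0$, this too is an element of $N$ plus $e$. Finally, an error $\lesssim\ep^{1/4}\de$ is at most $\de/8$ by our choice of $a$.
\end{proof}

\subsection{Non-isomorphism of $\Ga_Q$ and the free group factors}

\begin{proof}[Proof of Theorem \ref{thmnon}]
Let $\kappa=500a$, and let $I_0$ be the given set. Since $\rho(I_0)\le|I_0|$, taking $C$ large ensures both that $L$ is large and that \eqref{dense} holds.

Suppose $\Ga_Q*B$ is an interpolated free group factor. After replacing $B$ by $B*L(\fz_\infty)$, we may assume that $N=\Ga_Q*B\cong L(\fz_\infty)$, by \cite{Dyk}. Let $\vartheta_t$ and $\iota$ be as in Subsection \ref{malleable}. Write $\zeta=(Z,\La)$, normed as in Proposition \ref{barrier}, and put
\[
\Delta(t)=\inf_{u\text{ unitary}}\|u\vartheta_t(\zeta)u^*-\zeta\| .
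\]

Suppose $\Delta(t)<\de$. By Proposition \ref{barrier}, some conjugate $u\vartheta_t(\zeta)u^*$ lies within $\de/4$ of $N$. It therefore lies within $\de/2$ of its image under $\iota$, which is $\iota(u)\vartheta_{-t}(\zeta)\iota(u)^*$. Applying $\vartheta_t$ gives $\Delta(2t)\le\de/2$. Since $\Delta(2^{-k}\pi/2)<\de$ for large $k$, we conclude that $\Delta(\pi/2)<\de$.

On the other hand, put $X'=\vartheta_{\pi/2}(X)$. As an $N$-$\vartheta_{\pi/2}(N)$ bimodule, $L^2(\tilde N)$ is a multiple of the coarse bimodule. So the left action of $X_i$ splits as $l_i+l_i^*$, with $l_i$ satisfying the bound in \eqref{fock} and commuting with the right action of $X'$. As in \eqref{Pl}, $\|\Pi(XuX')\|_2\le C\ep$ for every unitary $u$. Hence
\[
\|uX'u^*-X\|_\pi^2=2-2\operatorname{Re}\langle\Pi(XuX'),u\rangle\ge2-C\ep .
\]
Since $\max_i\|Z_i-X_i\|\lesssim\ep$, this gives $\Delta(\pi/2)\ge1$, a contradiction.

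Finally, $A_Q$ is noncommutative, and the $C^*$-algebra of two or more free semicircular elements has a unique trace \cite{Avi}. An isomorphism between them would thus preserve the traces and extend to the von Neumann algebras.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
(i) If $\alpha\ge\frac12$, then $\rho(Q)\le q^2\sup_nn^{-1}\sum_{i,j\le n}(i+j)^{-1}\le2q^2$. If $\alpha<\frac12$, then $\rho(\{1,\dots,n\})\ge q^2n(2n)^{-2\alpha}$, which grows faster than any power of $\log n$.

(ii) By Cauchy--Schwarz, $\rho(Q)\le\|Q\|_{\ell^4}^2\le\|Q\|_{\ell^p}^2$ for $p\le4$. For $p>4$, use (i) with $2/p<\alpha<\frac12$ and $q$ arbitrarily small.

(iii) Here $\rho(I)$ is $q^2$ times the average degree of the subgraph induced on $I$. In a union of $k$ forests, that average degree is less than $2k$.
\end{proof}

\end{document}
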